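\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\smin}{\sigma_{\min}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{\bfseries A Two-Sided Group Spencer Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
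We prove that every finite group $G$ of order $n\ne2$ has signs $x_g\in\{\pm1\}$ such that, in every unitary representation $\pi$, \emph{all} singular values of $\sum_g x_g\pi(g)$ lie between $c\sqrt n$ and $C\sqrt n$, for universal constants $c,C>0$. The upper bound alone is the Group Spencer theorem. For cyclic groups, the two-sided bound is Littlewood's flat polynomial problem at the roots of unity. We also prove the two-sided bound for every orthonormal basis of unitaries in a real $C^*$-algebra whose center has small relative dimension. The main tool is a partial coloring argument that turns a gap on most of the spectrum into a gap on all of it.
\end{abstract}

\tableofcontents

\section{Introduction}

Spencer's theorem \cite{Spencer} balances $n$ vectors in $[-1,1]^n$ to within $O(\sqrt n)$, which is better than random signs achieve. Its noncommutative form, the Matrix Spencer conjecture, has recently been proved \cite{AS2,Kathuria}. A central test case came from finite groups. Akbas and Sra \cite{AS1}, and independently Bandeira and B\"olcskei \cite{BB}, showed that every group $G$ of order $n$ has signs with $\|\sum_gx_g\pi(g)\|=O(\sqrt n)$ in all unitary representations $\pi$.

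In the regular representation, the squared singular values of any signed sum have average exactly $n$. Thus the Group Spencer theorem says that no singular value needs to be much larger than the root mean square. It leaves open whether some must be much smaller.

\begin{problem}[Two-sided Group Spencer]\label{prob}
Does every large finite group have a signing for which all singular values of $\sum_gx_g\pi(g)$ are of order $\sqrt n$, with constants independent of the group?
\end{problem}

For cyclic groups this asks for a $\pm1$ polynomial whose modulus is of order $\sqrt n$ at every $n$th root of unity. Littlewood conjectured that such polynomials exist even on the whole circle, and Balister, Bollob\'as, Morris, Sahasrabudhe and Tiba proved it \cite{BBMST}.

The lower bound is not a convex constraint, so it does not define a discrepancy body. It also fails for general families of matrices: every signed sum of real skew-symmetric matrices of odd order is singular. Noncommutativity does not make random signs work either. In a large irreducible representation their singular values follow the quarter-circle law, which has no gap at zero.

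\subsection{Summary of Results}

We answer Problem~\ref{prob} affirmatively.

\begin{theorem}[Two-sided Group Spencer]\label{thm:group}
There are universal constants $c,C>0$ such that every finite group $G$ of order $n\ne2$ has signs $x\in\{\pm1\}^G$ with
\[
c\sqrt n\,|v|\le\Bigl|\sum_{g\in G}x_g\pi(g)v\Bigr|\le C\sqrt n\,|v|
\]
for every unitary representation $\pi$ of $G$ and every vector $v$ in its space.
\end{theorem}

Both bounds are optimal up to the constants. The exception is necessary, since every signing of the group of order two is singular.

\begin{corollary}[Approximate Hadamard matrices with any regular symmetry]
For every finite group $G$ of order $n\neq2$ there is a $\pm1$ matrix $(x_{gh^{-1}})_{g,h\in G}$ with condition number at most $C/c$. Its determinant has modulus at least $c^nn^{n/2}$.
\end{corollary}
\begin{proof}
This matrix is $\sum_gx_g\pi(g)$ for the left regular representation $\pi$.
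\end{proof}

\subsection{Extension to algebras with small center}

For groups that are far from abelian, the proof uses only the algebra. Let $\cA$ be a real $C^*$-algebra of real dimension $n$, and let $\tau$ be the normalized trace of its left regular representation. A \emph{unitary basis} is a family of unitaries $U_1,\dots,U_n\in\cA$ that is orthonormal for $\ip AB=\tau(A^*B)$. Write
\[
\kappa(\cA)=\frac{\dim_\R(\text{center of }\cA)}{n}.
\]

\begin{theorem}[Two-sided algebraic Matrix Spencer]\label{thm:alg}
There are universal constants $\kappa_0,c,C>0$ with the following property. If $\kappa(\cA)\le\kappa_0$, then every unitary basis of $\cA$ has signs for which all singular values of $\sum_ix_iU_i$ lie in $[c\sqrt n,C\sqrt n]$.
\end{theorem}

The elements of $G$ form a unitary basis of $\R[G]$. Here $\kappa$ is the number of conjugacy classes divided by $|G|$, which is the probability that two random elements commute. Theorem~\ref{thm:alg} also covers, for example, the real Pauli basis of $M_{2^k}(\R)$ for large $k$.

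\subsection{Discussion and Related Work}

The results of \cite{AS1,BB,AS2,Kathuria} bound the largest singular value. We use them only to round fractional colorings that are already close to integral.

Two-sided bounds were known for particular groups. For cyclic groups they follow from \cite{BBMST}, as Steinerberger observed \cite{Steinerberger}. A recent preprint \cite{Ultraflat} obtains constants $1\pm o(1)$ in that case. Hadamard difference sets give $c=C=1$ in special groups of square order; see \cite{McFarland,Dillon}. Without a symmetry requirement, approximate Hadamard matrices of all orders were constructed by Dong and Rudelson \cite{DR} and sharpened by Alexeev, Jasper and Mixon \cite{AJM}. We know of no earlier lower bound of order $\sqrt n$ that holds for arbitrary groups.

The proof has three parts.
\begin{enumerate}
\item It suffices to find a nearly integral fractional coloring of bounded norm for which at most an $\varepsilon_0c^{24}$ fraction of the singular values lie below $c$ (Proposition~\ref{prop:gap}).
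\item If $\kappa$ is small, we lift the singular values of a random coloring that lie below a small constant $a$. This changes each coefficient by only $O(a^{5/4})$, and the resulting rounding noise is too weak to close the gap.
\item If $\kappa$ is not small, $G$ has a large subgroup of nilpotency class at most two. There we construct a well-conditioned fractional coloring and round it so that the error has small \emph{rank}.
\end{enumerate}

Several ideas are borrowed. Repairing a small bad part of the spectrum by a discrepancy argument is the strategy of \cite{BBMST}. Our use of quantization and entropy descends from \cite{Spencer}. Lemma~\ref{lem:tame} uses a conditioning argument of the kind in \cite{RT}, and it is related to the Boolean small-ball estimates of \cite{AS3}. Placing different characters on different cosets is the method of McFarland and Dillon \cite{McFarland,Dillon}. A recursion of the form \eqref{eq:recursion} is used for Littlewood polynomials in \cite{Maxima}.

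We do not optimize the constants. We do not determine whether they can be taken to be $1\pm o(1)$ for all groups, or whether Theorem~\ref{thm:alg} holds for all algebras of large dimension.

\section{Preliminaries}

Unless a dependence is indicated, $C$ denotes a universal constant that may change from line to line. By the Wedderburn decomposition,
\[
\cA=\bigoplus_\alpha M_{d_\alpha}(\F_\alpha),\qquad \F_\alpha\in\{\R,\C,\mathbb H\},\qquad
\tau=\sum_\alpha w_\alpha\tr_\alpha,\qquad w_\alpha=\frac{d_\alpha^2\dim_\R\F_\alpha}{n},
\]
where $\tr_\alpha=d_\alpha^{-1}\operatorname{Re}\operatorname{Tr}$ on block $\alpha$. There are at most $\kappa n$ blocks. Ranks and singular values in a block are taken over $\F_\alpha$.

We write $\|A\|$ for the operator norm, $\smin(A)$ for the least singular value, and $\|A\|_p=\tau(|A|^p)^{1/p}$. Let $\rk(A)$ be the trace of the support projection of $A$, and let
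\[
\mu_t(A)=\tau\bigl(\mathbf 1_{[0,t)}(|A|)\bigr)
\]
be the fraction of singular values below $t$. The min--max principle in each block gives
\begin{equation}\label{eq:weyl}
\mu_{t/2}(A+B)\le\mu_t(A)+4t^{-2}\|B\|_2^2,\qquad \mu_t(A+B)\le\mu_t(A)+\rk(B).
\end{equation}
A unitary representation of $G$ extends to a unital $*$-homomorphism on $\R[G]$. It therefore suffices to prove Theorem~\ref{thm:group} for singular values in $\R[G]$.

\subsection{Colorings and Rounding}

Fix a unitary basis. We normalize coefficients by
\[
A=n^{-1/2}\sum_iA[i]\,U_i,\qquad A[i]=\sqrt n\ip{U_i}{A},\qquad |A|_\infty=\max_i|A[i]|.
\]
Then $\|A\|_2^2=n^{-1}\sum_iA[i]^2$. An element $y\in\cA$ is a \emph{fractional coloring} if $|y|_\infty\le1$. Its \emph{defect} is
\[
\delta(y)=n^{-1}\sum_i(1-|y[i]|),
\]
and it is a \emph{coloring} if $\delta(y)=0$. In this normalization we seek a coloring whose singular values lie in $[c,C]$.

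Let $\Gamma\in\cA$ have independent standard Gaussian coefficients. Its law does not depend on the basis. Its blocks are independent Gaussian matrices whose real coordinates have variance $1/(d_\alpha\dim_\R\F_\alpha)$. For self-adjoint $A$, unitary invariance gives
\begin{equation}\label{eq:average}
\frac1n\sum_iU_iAU_i^*=\E\,\Gamma A\Gamma^*=\bigoplus_\alpha(\tr_\alpha A)I_{d_\alpha},
\end{equation}
and the same holds with $U_i^*$ in place of $U_i$.

\begin{theorem}[Matrix Spencer, {\cite[Theorem 1.1]{Kathuria}}]\label{thm:ms}
Real symmetric contractions $A_1,\dots,A_s$ of order $d\ge s$ have signs with $\|\sum_i\varepsilon_iA_i\|\le C\sqrt{s(1+\log(2d/s))}$.
\end{theorem}

The weaker logarithmic factor in \cite{AS2} would serve equally well. The next lemma is the binary rounding argument of \cite{LSV}.

\begin{lemma}[Rounding]\label{lem:round}
Every fractional coloring $y$ has a coloring $x$ with $\|x-y\|\le C\delta(y)^{1/3}$.
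\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:ms} to the symmetric dilations of the $U_i$ in the regular representation. Every $S\subseteq[n]$ then has signs with
\[
\Bigl\|n^{-1/2}\sum_{i\in S}\varepsilon_iU_i\Bigr\|\le C(|S|/n)^{1/3}.
\]
Write $y[i]=s_i(1-2p_i)$ with $s_i=\pm1$ and $0\le p_i\le1/2$, so that $\sum_ip_i\le n\delta$ for $\delta=\delta(y)$. By approximation we may assume that the $p_i$ are dyadic.

Process the binary digits from last to first. At digit $j\ge1$, let $S_j$ be the set of $i$ for which $p_i$ is an odd multiple of $2^{-j}$. Add $\pm2^{-j}s_i\varepsilon_i$ to these $p_i$, choosing the common sign so that $\sum_ip_i$ does not increase. Since $|S_j|\le2^jn\delta$, this moves $y$ by at most $C2^{-j}(2^j\delta)^{1/3}$. At the end every $p_i$ is $0$ or $1$. Summing over $j$ proves the lemma.
\end{proof}

\subsection{Entropy Estimates}

We write $\Ent$ for Shannon entropy. Comparison with the geometric distribution shows that an integer-valued random variable satisfies
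\begin{equation}\label{eq:integer}
\Ent(V)\le C(\E|V|)^{1/2}.
\end{equation}

\begin{lemma}[Conditional means]\label{lem:entropy}
Let $\xi\in\cA$ be random with $\E e^{\sqrt n\ip B\xi}\le e^{K^2\|B\|_2^2/2}$ for all $B\in\cA$. Every discrete random variable $V$ satisfies
\[
\E\bigl\|\E[\xi\mid V]\bigr\|_2^2\le 2K^2\Ent(V)/n.
\]
\end{lemma}
\begin{proof}
Let $m$ be the mean of $\xi$ on an event of probability $p$. By Jensen's inequality, $\sqrt n\ip Bm\le\log(1/p)+K^2\|B\|_2^2/2$. Taking $B=\sqrt n\,m/K^2$ gives $n\|m\|_2^2\le2K^2\log(1/p)$. Now average over the values of $V$.
\end{proof}

\section{Proof of the Algebraic Theorem}

\subsection{From a Partial Gap to a Full Gap}

The following criterion holds for every $\cA$ and every unitary basis. It matters that the threshold $s$ does not depend on $M$.

\begin{proposition}[Gap criterion]\label{prop:gap}
There is a universal $\varepsilon_0\in(0,1)$ with the following property. Let $0<c\le1\le M$ and $s=\varepsilon_0c^{24}$. Suppose that a fractional coloring $y$ satisfies
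\[
\|y\|\le M,\qquad\delta(y)\le s,\qquad\mu_c(y)\le s.
\]
Then some coloring $x$ has $\smin(x)\ge c/400$ and $\|x\|\le CM$.
\end{proposition}

We prove this in three steps. We first modify a random partial isometry so that all its coefficients are small. We then use it repeatedly to raise small singular values. Finally, we remove the few that remain by a skew-adjoint perturbation.

\paragraph{Step 1: Partial isometries with small coefficients.}
Let $P,Q\in\cA$ be projections with $\rank P_\alpha\le\rank Q_\alpha$ in every block. Let $W\in P\cA Q$ be uniformly distributed subject to $WW^*=P$, independently in the different blocks.

\begin{lemma}\label{lem:haar}
Suppose that $\rank Q_\alpha\ge\theta d_\alpha$ whenever $P_\alpha\ne0$. Let $B_1,\dots,B_N\in\cA$, $\eta>0$ and $q\ge1$. There is a function $z\in P\cA Q$ of $W$ such that $\|z\|\le2$, $\sqrt n|\ip{B_i}z|\le\eta$ for all $i$, and
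\[
\tau(P)-\E\|z\|_2^2=\E\|W-z\|_2^2\le\frac{C_q}{\theta n}\sum_{i=1}^N\left(\frac{\|PB_iQ\|_2}{\eta\sqrt\theta}\right)^q.
\]
\end{lemma}
\begin{proof}
Consider one block, in which the ranks are $1\le r\le r'$. Let $X$ be an $r\times r'$ Gaussian matrix whose real coordinates have variance $1/(r'\dim_\R\F_\alpha)$. We may write $X=(XX^*)^{1/2}W_\alpha$ with independent factors. By invariance, $\E(XX^*)^{1/2}$ is a scalar. The normalized traces of $XX^*$ and $(XX^*)^2$ have means $1$ and $O(1)$, so H\"older's inequality bounds this scalar below by a universal constant. Thus $W_\alpha$ is a bounded multiple of $\E[X\mid W_\alpha]$.

The variance of $\sqrt n\ip BX$ is $(d_\alpha/r')\|P_\alpha BQ_\alpha\|_2^2$. Jensen's inequality and independence of the blocks now give
\begin{equation}\label{eq:subg}
\E e^{\sqrt n\ip BW}\le\exp\bigl(C\|PBQ\|_2^2/\theta\bigr)\qquad(B\in\cA).
\end{equation}

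Put $\xi_i=\sqrt n\ip{B_i}W$, and let $V_i$ be a nearest integer to $\xi_i/\eta$. Then $|V_i|\le(2|\xi_i|/\eta)^{2q}$. By \eqref{eq:subg} and \eqref{eq:integer},
\[
\Ent(V_i)\le C_q\bigl(\|PB_iQ\|_2/(\eta\sqrt\theta)\bigr)^q.
\]
Set $V=(V_i)_i$ and $z=W-\E[W\mid V]$. Then $\|z\|\le2$. Given $V$, the variable $\xi_i$ and its conditional mean lie in one interval of length $\eta$, which bounds $\ip{B_i}z$. The identity in the statement follows from orthogonality of conditional expectation. The inequality follows from Lemma~\ref{lem:entropy}, \eqref{eq:subg} and subadditivity of entropy.
\end{proof}

\paragraph{Step 2: Partial coloring of singular values.}
Ordinary partial coloring moves coordinates to the boundary of the cube. The next lemma moves singular values away from zero in the same way.

\begin{lemma}\label{lem:fill}
Let $P,Q$ be projections with $\rank P_\alpha\le\rank Q_\alpha$ for all $\alpha$, and let $y\in P\cA Q$ be a contraction. Let $B_i$ be at most $2n$ elements with $\|B_i\|_4\le3$. There is a contraction $y'\in P\cA Q$ with
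\[
\sqrt n\,|\ip{B_i}{y'-y}|\le C\tau(P)^{1/8}\qquad\text{for all }i,
\]
such that in each block at least one of the following holds:
\begin{enumerate}
\item[(a)] $y'y'^*\succeq P/4$;
\item[(b)] on the range of $Q$, the matrix $y'^*y'$ has fewer than $d_\alpha/4$ eigenvalues below $1/4$.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with $y_0=y$. Call a block unfinished if neither alternative holds for $y_k$. In these blocks let $P_k\le P$ and $Q_k\le Q$ be the spectral projections for $[0,1/4)$ of $y_ky_k^*$ and $y_k^*y_k$, restricted to the ranges of $P$ and $Q$. In all other blocks set $P_k=Q_k=0$. Then $P_ky_k=y_kQ_k$. In each unfinished block, the rank of $Q_k$ is at least $d_\alpha/4$ and at least the rank of $P_k$.

Put $s_k=\tau(P_k)$ and suppose $s_k>0$. H\"older's inequality gives $\|P_kB_iQ_k\|_2\le3s_k^{1/4}$. Apply Lemma~\ref{lem:haar} with $\theta=1/4$, $q=8$ and $\eta=Ks_k^{1/8}$, where $K$ is a large universal constant. The error there is at most $CK^{-8}s_k\le s_k/2$. Hence some $z\in P_k\cA Q_k$ satisfies
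\[
\|z\|\le2,\qquad\|z\|_2^2\ge s_k/2,\qquad\sqrt n|\ip{B_i}z|\le Ks_k^{1/8}.
\]
Change its sign if necessary so that $\ip{y_k}z\ge0$, and set $y_{k+1}=y_k+z/4$. Only the corner $P_ky_kQ_k$ changes, and that corner had norm at most $1/2$. Thus $y_{k+1}$ is a contraction and $P_{k+1}\le P_k$.

The potential $\Psi_k=\tau(P_k(1-y_ky_k^*))$ lies in $[3s_k/4,s_k]$, and
\[
\Psi_{k+1}\le\tau\bigl(P_k(1-y_{k+1}y_{k+1}^*)\bigr)\le\Psi_k-\frac{s_k}{32}\le\frac{31}{32}\Psi_k .
\]
A nonzero projection has trace at least $1/n$, so the process stops. The geometric decay gives $\sum_ks_k^{1/8}\le C\tau(P)^{1/8}$.
\end{proof}

\paragraph{Step 3: Removing the remaining small singular values.}

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
Let $P,Q$ be the left and right spectral projections of $y$ for singular values in $[0,c)$. Apply Lemma~\ref{lem:fill} to $PyQ/c$ with $B_i=U_i$, and put $y_1=y-PyQ+cy'$. Then
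\[
|y_1-y|_\infty\le Cs^{1/8},\qquad\|y_1\|\le M,\qquad\|y_1\|_2\le2,\qquad\mu_{c/2}(y_1)\le s.
\]
In each block, fewer than $d_\alpha/4$ singular values of $y_1$ lie below $c/2$.

Write $y_1=uh$ with $u$ unitary and $h\succeq0$. Put $m_\alpha=4\tr_\alpha h$, so that $m_\alpha\ge c/2$. Define, block by block,
\[
R=\mathbf 1_{[0,c/2)}(h),\qquad E=\mathbf 1_{[c/2,m_\alpha]}(h),\qquad L=\sqrt{m_\alpha}\,I.
\]
At most $d_\alpha/4$ eigenvalues of $h_\alpha$ exceed $m_\alpha$. Therefore
\begin{equation}\label{eq:ranks}
\rank E_\alpha-\rank R_\alpha\ge\tfrac34d_\alpha-2\rank R_\alpha>d_\alpha/4 .
\end{equation}
Also $\|L\|_4^4\le16\|h\|_2^2\le64$.

Apply Lemma~\ref{lem:fill} to $0\in R\cA E$, with the $2n$ elements $Lu^*U_i$ and $LU_i^*u$, and call the result $W$. By \eqref{eq:ranks}, the kernel of $W$ in the range of $E$ is too large for alternative (b). Hence $WW^*\succeq R/4$. Put
\[
y_2=u\bigl(h+L(W-W^*)\bigr).
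\]
We have $\ip{U_i}{uLW}=\ip{Lu^*U_i}W$ and $\ip{U_i}{uLW^*}=\ip{LU_i^*u}W$. It follows that $|y_2-y_1|_\infty\le Cs^{1/8}$. Moreover, $\|y_2\|\le M+4\sqrt M\le5M$.

We claim that $\smin(y_2)\ge c/100$. Suppose that a unit vector $v$ in block $\alpha$ has $\gamma:=|y_2v|\le c/100$. Since $W-W^*$ is skew-adjoint, $v^*hv\le\gamma$. Consequently
\[
|(1-R)v|^2\le2\gamma/c\le1/50,\qquad|hEv|^2\le m_\alpha\gamma.
\]
Applying $E$ to $u^*y_2v$ gives $|hEv-\sqrt{m_\alpha}\,W^*v|\le\gamma$. Hence
\[
|Rv|\le2|W^*v|\le2\bigl(\gamma/\sqrt{m_\alpha}+\sqrt\gamma\bigr)<1/4 .
\]
These bounds contradict $|v|=1$, which proves the claim.

Finally, let $\eta=|y_2-y|_\infty\le Cs^{1/8}$. For small $\varepsilon_0$ we have $\eta\le1$. Then $y_2/(1+\eta)$ is a fractional coloring with defect at most $s+2\eta$ and least singular value at least $c/200$. Lemma~\ref{lem:round} rounds it with error at most $Cs^{1/24}=C\varepsilon_0^{1/24}c$. This is at most $c/400$ when $\varepsilon_0$ is small enough.
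\end{proof}

\subsection{Random Colorings in Large Blocks}

For the rest of this section, consider a sequence of algebras with unitary bases and $\kappa\to0$. The notation $o(1)$ refers to this sequence. We have $n\to\infty$ and, for each fixed $D$,
\begin{equation}\label{eq:large}
\sum_{d_\alpha\le D}w_\alpha\le4D^2\kappa=o(1).
\end{equation}
A random coloring can still have large norm because of the small blocks. We first show that changing few of its signs corrects this.

\begin{lemma}[Correcting the norm]\label{lem:tame}
Let $x$ be a random coloring with independent coefficients and mean $m$. There is a coloring $x'$, determined by $x$, such that $\|x'\|\le\|m\|+C$ and $\E\|x'-x\|_2^2=o(1)$, uniformly in $m$.
\end{lemma}
\begin{proof}
Put $\xi=x-m$. For unit vectors $v,v'$ in block $\alpha$, Hoeffding's lemma shows that $\operatorname{Re}(v^*\xi_\alpha v')$ is subgaussian with variance proxy at most $1/d_\alpha$. A net argument gives a universal $C_0$ with
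\[
\Pr(\|\xi_\alpha\|>C_0t)\le e^{-t^2d_\alpha}\qquad(t\ge1).
\]
Let $T_\alpha$ be the least integer $t\ge0$ with $\|\xi_\alpha\|\le C_0(t+1)$. Then $\E T_\alpha\le Ce^{-d_\alpha}$.

For $t\ge1$, partition the operator-norm ball of radius $C_0(t+1)$ in this block into at most $(2t+3)^{4d_\alpha^2}$ cells of diameter at most $2C_0$. For $t=0$ use a single cell. Let $V$ record, for every $\alpha$, the value of $T_\alpha$ and the cell containing $\xi_\alpha$. By \eqref{eq:integer},
\[
\Ent(V)\le C\sum_\alpha d_\alpha^2e^{-d_\alpha/2}\le C\kappa n .
\]

Put $\beta=\kappa^{1/3}$. After revealing $V$, repeatedly reveal the first coefficient $x[i]$ whose current conditional mean differs from $m[i]$ by more than $\beta$. Stop when no unrevealed coefficient has this property, and let $S$ be the set of revealed indices.

The expected relative entropy of the law of $x$ given $V$, with respect to the law of $x$, equals $\Ent(V)$. The latter law is a product measure, so the chain rule applies in the adaptive order in which we reveal coefficients. By Pinsker's inequality, each step contributes at least $\beta^2/2$. Thus
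\[
\E|S|\le2\Ent(V)/\beta^2\le C\beta n.
\]

Let $\bar x$ be the conditional mean of $x$ when we stop. Colorings with the same value of $V$ are within $2C_0$ of each other, so $\|x-\bar x\|\le2C_0$. Set
\[
y=(m+x-\bar x)/(1+\beta).
\]
The numerator has coefficient $m[i]$ for $i\in S$. For $i\notin S$, its coefficient is within $\beta$ of $x[i]$. Therefore $y$ is a fractional coloring, $\|y\|\le\|m\|+2C_0$, and both $\E\delta(y)$ and $\E\|y-x\|_2^2$ are $O(\beta)$. Apply Lemma~\ref{lem:round} to $y$.
\end{proof}

The next lemma supplies the starting point. Part (iii) improves the trivial bound $\|PU_iQ\|_2^2\le\tau(P)\le a$ to order $a^2$. This gain is what will keep the rounding noise small.

\begin{lemma}[A typical coloring]\label{lem:start}
Fix $0<a\le1/10$. There are colorings $X,X'$ and a central projection $\Pi$ such that:
\begin{enumerate}
\item[(i)] $\|X'\|\le C$, $\|X'-X\|_2=o(1)$ and $\tau(1-\Pi)=o(1)$.
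\item[(ii)] In each block of $\Pi\cA$, the proportion of singular values of $X$ below $a$ lies in $[a/2,a]$, and $\tr_\alpha\bigl(\max(|X|,a)^{-1}\bigr)\le2\log(1/a)$.
\item[(iii)] Let $P,Q\le\Pi$ be the left and right spectral projections of $X$ for $[0,a)$ in these blocks. Then $\|PU_iQ\|_2^2\le8a^2$ for all but $o(n)$ indices $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $X$ uniformly at random, and obtain $X'$ from Lemma~\ref{lem:tame}. For $t>0$ put
\[
R_t(X)=t^2(t^2+X^*X)^{-1},\qquad F_i(X)=\tau\bigl(R_a(X^*)U_iR_a(X)U_i^*\bigr).
\]
The matrix $R_t(X)$ is a corner of $t\operatorname{Im}(\widetilde X-\mathrm it)^{-1}$, where $\widetilde X$ is the Hermitian dilation of $X$. Its first three derivatives in directions of operator norm one are therefore bounded in terms of $t$ alone. Replace the coefficients of $X$ by Gaussians one at a time and expand to third order. This gives
\begin{equation}\label{eq:lindeberg}
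\E\Phi(X)-\E\Phi(\Gamma)=O_{t,a}(n^{-1/2})
\end{equation}
for $\Phi=(\tr_\alpha R_t-b)^2$ and for $\Phi=(F_i-b)^2$, where $b\in[0,1]$. The estimate is uniform in $\alpha$, $i$ and $b$.

As $d_\alpha\to\infty$, the singular value distribution of $\Gamma_\alpha$ converges in probability to the quarter-circle law $\nu$. Its density is $\pi^{-1}\sqrt{4-r^2}$ on $[0,2]$. The values of $\tr_\alpha R_t$ give the Stieltjes transform of the squared singular values on the negative axis. Since $n\ge d_\alpha^2$, estimate \eqref{eq:lindeberg} shows that $X_\alpha$ has the same limit, uniformly as $d_\alpha\to\infty$. We have
\[
0.55a\le\nu[0,a]\le0.64a,\qquad\int\frac{d\nu(r)}{\max(r,a)}\le\frac2\pi\Bigl(1+\log\frac2a\Bigr)<2\log\frac1a .
\]
Let $\Pi$ select the blocks that satisfy (ii). By \eqref{eq:large}, $\E\tau(1-\Pi)=o(1)$.

Multiplying $\Gamma$ on the left by an independent Haar unitary preserves its law. It fixes $R_a(\Gamma)$ and conjugates $R_a(\Gamma^*)$. Hence, for every $i$,
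\[
\E F_i(\Gamma)=\sum_\alpha w_\alpha\E(\tr_\alpha R_a(\Gamma))^2
=\Bigl(\int\frac{a^2\,d\nu(r)}{a^2+r^2}\Bigr)^2+o(1)\le a^2+o(1).
\]
By the resolvent identity, $F_i$ is $O_a(1)$-Lipschitz for $\|\cdot\|_2$. The Gaussian Poincar\'e inequality then gives $\operatorname{Var}F_i(\Gamma)=O_a(1/n)$. Using \eqref{eq:lindeberg}, we obtain $\Pr(F_i(X)>2a^2)=o(1)$ uniformly in $i$.

Since $P\preceq2R_a(X^*)$ and $Q\preceq2R_a(X)$, we have $\|PU_iQ\|_2^2\le4F_i(X)$. By Markov's inequality, one realization of $X$ satisfies all the claims.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:alg}}

Let $a$ be a small universal constant, fixed at the end. We show that along any sequence with $\kappa\to0$, Proposition~\ref{prop:gap} eventually applies with $c=a/8$ and a universal $M$. This suffices, since otherwise counterexamples with these constants would form such a sequence.

\paragraph{Step 1: Lifting the bottom of the spectrum.}
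Take $X,X',\Pi,P,Q$ from Lemma~\ref{lem:start}. Apply Lemma~\ref{lem:haar} with
\[
B_i=U_i,\qquad\theta=a/2,\qquad\eta=a^{1/4},\qquad q=200.
\]
The ratio $\|PU_iQ\|_2/(\eta\sqrt\theta)$ is at most $4a^{1/4}$ for all but $o(n)$ indices, and it is $O_a(1)$ for every index. We may therefore fix $W,z\in P\cA Q$ with
\[
WW^*=P,\quad W^*W=Q,\quad\|z\|\le2,\quad|z|_\infty\le a^{1/4},\quad\|W-z\|_2^2\le Ca^{49}+o(1).
\]
Put $Y=X+2aW$. On the corner $P\cA Q$ its singular values are at least $a$. Elsewhere they are those of $X$. Thus $\Pi Y=uh$ in $\Pi\cA$, with $u$ unitary, and
\begin{equation}\label{eq:h}
h\succeq a\Pi,\qquad\tr_\alpha h^{-1}\le2\log(1/a).
\end{equation}

\paragraph{Step 2: Rounding without closing the gap.}
Let $\rho=2a^{5/4}$ and $m=(X'+2az)/(1+\rho)$. This is a fractional coloring with $\|m\|\le C$ and $1-m[i]^2\le4\rho$ for all $i$. Let $x$ be the random coloring with independent coefficients and mean $m$. Put $\xi=(1+\rho)(x-m)$. Its coefficients are centered, bounded by $4$, and have variance at most $16\rho$.

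In $\Pi\cA$ define $T=h^{-1/2}u^*\xi h^{-1/2}$. Then $\Pi(Y+\xi)=uh^{1/2}(\Pi+T)h^{1/2}$, so
\begin{equation}\label{eq:T}
\mu_{a/2}(Y+\xi)\le\tau(1-\Pi)+\tau\bigl(\mathbf 1_{(1/2,\infty)}(|T|)\bigr).
\end{equation}
The element $T$ is the sum of the independent centered elements
\[
T_i=n^{-1/2}\xi[i]\,h^{-1/2}u^*U_ih^{-1/2},\qquad\|T_i\|\le\frac4{a\sqrt n}.
\]
By \eqref{eq:average} and \eqref{eq:h}, both $\sum_i\E T_iT_i^*$ and $\sum_i\E T_i^*T_i$ have norm at most
\[
32\rho\,a^{-1}\log(1/a)=64a^{1/4}\log(1/a)\le a^{1/5}
\]
when $a$ is small.

We use Tropp's inequality for independent self-adjoint random matrices \cite[Lemma 3.4]{Tropp}:
\[
\E\operatorname{Tr}\exp\Bigl(\sum_iS_i\Bigr)\le\operatorname{Tr}\exp\Bigl(\sum_i\log\E e^{S_i}\Bigr).
\]
Let $S_i$ be the dilation of $a^{-1/10}T_i$ in the regular representation of $\cA$. For large $n$ we have $\|S_i\|\le1$, and hence $\log\E e^{S_i}\preceq\E S_i^2$. Since $\sum_i\E S_i^2\preceq I$, the expected normalized trace of $\exp(\sum_iS_i)$ is at most $e$. Markov's inequality and \eqref{eq:T} give
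\[
\E\mu_{a/2}(Y+\xi)\le6\exp(-a^{-1/10}/2)+o(1).
\]

\paragraph{Step 3: Applying the gap criterion.}
Lemma~\ref{lem:tame} turns $x$ into a coloring $x'$ with $\|x'\|\le C$. We have
\[
(1+\rho)x'=Y+\xi+\Delta,\qquad\Delta=(X'-X)+2a(z-W)+(1+\rho)(x'-x),
\]
and $\E\|\Delta\|_2^2\le Ca^{51}+o(1)$. By \eqref{eq:weyl} and $1+\rho\le2$,
\[
\E\mu_{a/8}(x')\le6\exp(-a^{-1/10}/2)+Ca^{49}+o(1).
\]
Fix $a$ so small that the first two terms sum to less than $\varepsilon_0(a/8)^{24}$. Far enough along the sequence, some realization of $x'$ satisfies the hypotheses of Proposition~\ref{prop:gap}. \qed

\section{Proof: Arbitrary Finite Groups}

It remains to treat groups whose commuting probability exceeds $\kappa_0$. We use three published results.

\begin{theorem}[Neumann \cite{Neumann}; see also \cite{Eberhard}]\label{thm:neumann}
For each $\varepsilon>0$ there is an integer $m\ge2$ with the following property. Every finite group with commuting probability at least $\varepsilon$ has a subgroup $N$ of index at most $m$ whose commutator subgroup $N'$ is central in $N$ and has order at most $m$.
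\end{theorem}

\begin{theorem}[Hall \cite{Hall}]\label{thm:hall}
Let $b_1,\dots,b_r$ be a sequence with sum zero in an abelian group of order $r$. There is an enumeration $a_1,\dots,a_r$ of the group such that $a_1+b_1,\dots,a_r+b_r$ is also an enumeration.
\end{theorem}

\begin{theorem}[Flat Littlewood polynomials \cite{BBMST}]\label{thm:flat}
There are constants $0<c_1\le1\le C_1$ such that, for every positive integer $r\ne2$, some polynomial $F(\zeta)=\sum_{i=0}^{r-1}\pm\zeta^i$ satisfies $c_1\sqrt r\le|F(\zeta)|\le C_1\sqrt r$ for all $|\zeta|=1$.
\end{theorem}

\subsection{Rounding with an Error of Small Rank}

We will confine the rounding error to a small set of characters. This set must contain many translates of every set of bounded size.

\begin{lemma}\label{lem:thick}
Given $s\in(0,1)$ and $B\in\mathbb N$, put $\rho=\frac12(s/4)^B$. Every sufficiently large finite abelian group $\Lambda$ has a subset $\Sigma=\Sigma^{-1}$ with $|\Sigma|\le s|\Lambda|$ and the following property. For every $S\subseteq\Lambda$ with $|S|\le B$, at least $\rho|\Lambda|$ elements $\theta$ satisfy $\theta S\subseteq\Sigma$.
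\end{lemma}
\begin{proof}
Include each element in $\Sigma_0$ independently with probability $s/4$. For fixed $S$, the number of $\theta$ with $\theta S\subseteq\Sigma_0$ has mean at least $2\rho|\Lambda|$. Changing one inclusion changes this number by at most $B$. By the bounded differences inequality, it falls below $\rho|\Lambda|$ with probability $e^{-\Omega_{s,B}(|\Lambda|)}$. There are at most $(|\Lambda|+1)^B$ sets $S$, and $|\Sigma_0|\le s|\Lambda|/2$ with probability tending to one. Take $\Sigma=\Sigma_0\cup\Sigma_0^{-1}$.
\end{proof}

For a linear character $\chi$ of a subgroup $L$, write $p_\chi=|L|^{-1}\sum_{l\in L}\chi(l)l$. Distinct linear characters of $L$ give orthogonal projections, each of trace $1/|L|$.

\begin{lemma}[A partial isometry plus a low-rank error]\label{lem:class2}
Given $s\in(0,1)$ and $m\in\mathbb N$, there are $k_0$ and $M$ with the following property. Let $Z$ be a central subgroup of a finite group $H$, with $|Z|\le m$ and $H/Z$ abelian of order $k^2$, where $k\ge k_0$. Let $\omega$ be a character of $Z$. Let $e\in\R[Z]$ be $p_\omega$ if $\omega$ is real, and $p_\omega+p_{\bar\omega}$ otherwise.

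Then there is $u\in\R[H]$ with $uu^*=u^*u=e$ such that, for each $\lambda\in\{0,\sqrt{|Z|}/4\}$, some fractional coloring $y\in\R[H]$ satisfies
\[
\delta(y)\le s,\qquad\|y\|\le M,\qquad\rk(y-\lambda u)\le s.
\]
\end{lemma}
\begin{proof}
\emph{Step 1: The subgroup $L$.}
The map $(g,h)\mapsto\omega([g,h])$ is an alternating bicharacter of $H/Z$. In each Sylow subgroup of $H/Z$, a maximal isotropic subgroup equals its orthogonal complement. Its order is therefore at least the square root of the order of that Sylow subgroup. Hence $H/Z$ has an isotropic subgroup $L/Z$ of order $k$. The subgroup $L$ is normal of index $k$, and $\omega$ is trivial on $L'$. Thus $\omega$ has exactly $k$ extensions to linear characters of $L$, and their projections sum to $p_\omega$.

Let $\Lambda$ be the group of all linear characters of $L$, so that $k\le|\Lambda|\le|L|$. The abelian group $H/L$ acts on $\Lambda$ through $tp_\chi t^{-1}=p_{t\chi}$. Fix a transversal for $L$, and identify it with $H/L$. The element $p_\chi t$ is a partial isometry with left support $p_\chi$ and right support $p_{t^{-1}\chi}$. It is supported on the coset $Lt$, where its normalized coefficients are
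\begin{equation}\label{eq:atom}
(p_\chi t)[lt]=\frac{\sqrt{|H|}}{|L|}\chi(l)=\frac{\chi(l)}{\sqrt{|Z|}} .
\end{equation}

\emph{Step 2: The partial isometry.}
Let $\Omega$ consist of the sets $\nu=\{\chi,\bar\chi\}$ for which $\chi$ extends $\omega$. Then $|\Omega|\le k$. The real projections $q_\nu=\sum_{\chi\in\nu}p_\chi$ are mutually orthogonal and sum to $e$.

The group $H/L$ acts on $\Omega$. An orbit $O$ carries a regular action of the abelian group $(H/L)/S_O$, where $S_O$ is the stabilizer. List the elements of this quotient, and alter the last entry to make their sum zero. Theorem~\ref{thm:hall} then gives elements $b_\nu\in(H/L)/S_O$ such that $\nu\mapsto b_\nu^{-1}\nu$ permutes $O$ and no value of $b_\nu$ occurs more than twice.

Lift each $b_\nu$ to an element $t_\nu\in H/L$. With uniformly random lifts, a given $t$ is used at most $\sum_O2|O|/k\le2$ times in expectation. By integrality of bipartite flows, we can choose the lifts so that each $t$ is used at most twice. Set
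\[
u=\sum_{\nu\in\Omega}q_\nu t_\nu .
\]
The left supports and the right supports of the summands both run through all the $q_\nu$. Hence $uu^*=u^*u=e$. By \eqref{eq:atom}, the coefficients of $\lambda u$ on each coset $Lt$ form a function $v:L\to[-1,1]$ that is a linear combination of at most four characters.

\emph{Step 3: Moving the coefficients towards signs.}
On each coset, perform $I=\lceil8/s\rceil$ updates of the form
\begin{equation}\label{eq:recursion}
v\longmapsto v+\tfrac12(1-v^2)\operatorname{Re}(\zeta\theta),\qquad\theta\in\Lambda,\quad\zeta\in\{\pm1,\pm\mathrm i\}.
\end{equation}
The values remain in $[-1,1]$, because $(1-v^2)/2\le1-|v|$.

Let $D$ be the mean of $1-v^2$ over $L$. For any $\theta$, averaging over $\zeta$ increases $v^2$ pointwise by $(1-v^2)^2/8$. We can therefore choose $\zeta$ so that the new mean is at most $D-D^2/8$. After $I$ updates the mean is at most $8/I\le s$. Since $1-|v|\le1-v^2$, the resulting fractional coloring $y$ has $\delta(y)\le s$, whichever characters $\theta$ are used.

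\emph{Step 4: Choosing the characters.}
At every update, $1-v^2$ is a linear combination of characters in a set $S=S^{-1}$ of size at most some $B=B(I)$. The increment involves only characters in $\theta S\cup(\theta S)^{-1}$, and its Fourier coefficients have modulus at most one. By \eqref{eq:atom}, it adds at most $2B$ terms $b\,p_\chi t$, with distinct $\chi$ and $|b|\le\sqrt m$. Over all cosets and updates there are at most $2BIk$ such terms.

Take $k_0$ large enough for Lemma~\ref{lem:thick}, and let $\Sigma\subseteq\Lambda$ and $\rho$ be given by that lemma. Fix an integer $R>16B^2I/\rho$. Call $\chi$ \emph{saturated} if $p_\chi$ is already the left support of $R$ terms, or the right support of $R$ terms. At most $4BIk/R$ characters are saturated.

For an update on $Lt$, exclude $\theta$ if some $\chi\in\theta S\cup(\theta S)^{-1}$ has $\chi$ or $t^{-1}\chi$ saturated. This excludes at most
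\[
4B\cdot4BIk/R<\rho|\Lambda|
\]
choices. We can therefore always choose a $\theta$ that is not excluded and satisfies $\theta S\subseteq\Sigma$.

With these choices, the left support of $y-\lambda u$ lies under $\sum_{\chi\in\Sigma}p_\chi$. This projection has trace $|\Sigma|/|L|\le s$, which gives the rank bound. Each $p_\chi$ occurs at most $R$ times as a left support and at most $R$ times as a right support. The block Schur test gives $\|y-\lambda u\|\le R\sqrt m$. We may take $M=(R+1)\sqrt m$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:group}}

If $\kappa(\R[G])\le\kappa_0$, apply Theorem~\ref{thm:alg}. Otherwise take $N$ and $m$ from Theorem~\ref{thm:neumann} with $\varepsilon=\kappa_0$, so that $m$ is universal. We will verify the hypotheses of Proposition~\ref{prop:gap}. Norms, singular values and $\rk$ are unchanged when the algebra of a subgroup is included in $\R[G]$.

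\paragraph{Step 1: A subgroup of bounded index.}
The group $N$ is nilpotent. Write $N=N_1\times N_2$, where $N_1$ is the product of the Sylow subgroups for primes at most $m$. Then $N'\le N_1$, and $N_2$ is abelian of odd order.

If $|N_1/N'|<m$, then $|N_1|<m^2$, and we set $H_1=Z=1$. Otherwise set $Z=N'$, and choose $Z\le H_1\le N_1$ such that
\[
[H_1:Z]\text{ is a square},\qquad m\le[N_1:H_1]\le\max(m!,m^3).
\]
To find this index, start with the squarefree part of $|N_1/Z|$. Multiply it by squares of primes, keeping it a divisor of $|N_1/Z|$, until it is at least $m$. The abelian group $N_1/Z$ has a subgroup of that index.

For each prime with odd exponent in $|N_2|$, split off a cyclic direct factor whose order is an odd power of that prime. This gives $N_2=H_2\times K$, where $|H_2|$ is a square and $K$ is cyclic of odd order.

Put $H=H_1\times H_2$. The group $H/Z$ is abelian of square order $k^2$. The subgroup $H\times K$ has index $j\le j_0$ in $G$, where $j_0$ is universal. By Theorem~\ref{thm:flat}, there is a coloring $f\in\R[K]$ whose singular values lie in $[c_1,C_1]$.

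Set $c=c_1/(4\sqrt{j_0})$ and $s=\varepsilon_0c^{24}$. Take $k_0$ and $M$ from Lemma~\ref{lem:class2} with parameters $s/j_0$ and $m$.

\paragraph{Step 2: The case $k\ge k_0$.}
Let $e_1,\dots,e_b$ be the projections in $\R[Z]$ associated with the conjugate pairs of characters of $Z$. They sum to $1$, and $b\le|Z|\le[N_1:H_1]$. We may thus choose right coset representatives $t_1,\dots,t_j$ for $H\times K$ with $t_1,\dots,t_b\in N_1$. These first $b$ representatives commute with $Z$.

For $i\le b$, let $u_i$ and $y_i$ come from Lemma~\ref{lem:class2} for $e_i$ and $\lambda=\sqrt{|Z|}/4$. For $i>b$, let $y_i$ come from that lemma with $\lambda=0$. Define
\[
y=j^{-1/2}\sum_{i=1}^jy_ift_i,\qquad A=\frac{\sqrt{|Z|}}{4\sqrt j}\sum_{i=1}^bu_ift_i .
\]
The coefficient of $y$ at $hgt_i$, for $h\in H$ and $g\in K$, is $y_i[h]f[g]$. Hence $y$ is a fractional coloring with $\delta(y)\le s$ and $\|y\|\le\sqrt{j_0}\,MC_1$.

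The element $A$ is block diagonal with respect to the $e_i$. Each block has least singular value at least $c_1/(4\sqrt j)\ge c$. By \eqref{eq:weyl},
\[
\mu_c(y)\le\rk(y-A)\le j\cdot s/j_0\le s.
\]
Proposition~\ref{prop:gap} now gives the required coloring, with universal constants.

\paragraph{Step 3: The case $k<k_0$.}
Now the cyclic group $K=\langle g\rangle$ has index $j'\le j_1$ in $G$, where $j_1$ is universal. Put $r=|K|$, $c'=c_1/(2\sqrt{j_1})$ and $s'=\varepsilon_0(c')^{24}$. Fix a universal integer $\ell$ with
\[
2C_1\sqrt{j_1}\,\ell^{-1/4}\le c',\qquad\ell^{-1/4}\le s'/2.
\]
Assume that $n$ is large enough that $\ell/r\le s'/3$. Let $F$ be a polynomial from Theorem~\ref{thm:flat} with $\lfloor r/\ell\rfloor$ terms, and put
\[
J=r^{-1/2}(1+g+\dots+g^{\ell-1})F(g^\ell).
\]
This is a fractional coloring of $\R[K]$ with defect at most $\ell/r$. At the character $g\mapsto\zeta$, its modulus is at most
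\[
C_1\ell^{-1/2}\min\bigl(\ell,\,2/|1-\zeta|\bigr).
\]
Thus $\|J\|\le C_1\sqrt\ell$. Splitting the characters according to whether $|1-\zeta|\ge\ell^{-1/4}$ gives $J=J_1+J_2$, where
\[
\|J_1\|\le2C_1\ell^{-1/4},\qquad\rk(J_2)\le\ell^{-1/4}+1/r\le s'.
\]

Let $t_1=1,t_2,\dots,t_{j'}$ be right coset representatives for $K$, and set
\[
y=(j')^{-1/2}\Bigl(f+J\sum_{i\ge2}t_i\Bigr).
\]
This is a fractional coloring of $\R[G]$ with universally bounded norm and defect at most $s'$. Replacing $J$ by $J_1$ produces an element whose least singular value is at least $c_1/\sqrt{j_1}-c'=c'$. Hence $\mu_{c'}(y)\le\rk(J_2)\le s'$, and Proposition~\ref{prop:gap} applies again.

\paragraph{Step 4: Groups of bounded order.}
Only groups of universally bounded order remain. Give the identity the sign $-1$ and every other element the sign $+1$. In the regular representation, the singular values of the signed sum belong to $\{2,|n-2|\}$. They are nonzero when $n\ne2$, so adjusting the constants completes the proof. \qed

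\section*{Statement on LLM Use}
This paper, including its proofs, was produced by a language model. It has not been refereed or formally verified.

\end{document}
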